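\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,algorithm,algorithmic,float}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{restated}{Theorem \ref{thm:sparsify} (Full Statement)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\sgn}{sgn}

\title{Uniform Sampling for Regression on Graphs:\\ $\ell_p$ Flows and $p$-Laplacians in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Row sampling reduces a tall regression problem to a small one with the same row structure, and then relies on a fast solver for that structure. For incidence matrices of graphs, least squares has such a solver: it can be solved to high accuracy in nearly linear time. For $\ell_p$ losses with $p\neq2$, the best known high accuracy bound is $m^{1+o(1)}$.

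We give a nearly linear time algorithm for every fixed $1<p<\infty$. It solves weighted $\ell_p$ regression on graphs, $p$-Laplacian systems and weighted $\ell_p$-norm flow problems to error $\epsilon$ in time $m\log^{O_p(1)}(mU/\epsilon)$, where $U$ bounds the range of the data. More generally, each edge may have its own convex loss whose growth lies between two fixed powers.

The algorithm recurses on a uniform sample of the vertices. Its analysis rests on a structural result of independent interest: a graph with both capacities and lengths can be shrunk by a factor of about $k$, in time linear up to $\mathrm{poly}(k,\log(mU))$ factors, at a polylogarithmic loss that does not depend on $k$.
\end{abstract}

\section{Introduction}

Cohen, Lee, Musco, Musco, Peng and Sidford \cite{CLMMPS} showed that uniform sampling suffices for fast least squares regression. A uniform sample may approximate the data matrix badly, but it holds enough information to compute a better approximation. Their algorithms keep rows intact, so the small system left at the end can be passed to any solver that exploits the structure of those rows.

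The leading example is the incidence matrix $\mathbf A$ of a graph with $m$ edges. Its row for $e=(u,v)$ maps $x$ to $\nabla_ex=x_u-x_v$. Least squares is then a Laplacian system, and the whole problem can be solved to high accuracy in time $m\,\mathrm{polylog}\,m$ \cite{ST}. No additive term polynomial in the dimension remains.

Is the same true for $\ell_p$ regression, which minimizes $\sum_e w_e|\nabla_ex-g_e|^p$? This problem contains $p$-Laplacian systems and is dual to $\ell_p$-norm flow. To our knowledge the question was open for every $p\ne2$. The best previous bound is $m^{1+o(1)}$, from the convex flow algorithm of Chen, Kyng, Liu, Peng, Probst Gutenberg and Sachdeva \cite{CKLPPS}. We answer it for all $1<p<\infty$, and for a much wider class of losses.

Fix $1<a\le2\le b<\infty$. Call $\psi:\R\to\R$ \emph{admissible} if it is even and continuously differentiable, $\psi(0)=0$, and on $t>0$ the derivative $\psi'(t)$ is positive, $\psi'(t)/t^{a-1}$ is nondecreasing and $\psi'(t)/t^{b-1}$ is nonincreasing. Every positive combination of powers $|t|^p$ with $a\le p\le b$ is admissible.

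\begin{theorem}[Regression on Graphs in Nearly Linear Time]\label{thm:main}
Let each of the $m$ edges of a connected multigraph have an admissible loss $\psi_e$ with $\psi_e(1)\in[1/U,U]$. Let $g\in\R^E$ and $d\in\R^V$ have entries in $[-U,U]$, with $\sum_v d_v=0$. Define
\[
F(x)=\sum_e\psi_e(\nabla_ex-g_e)-d^\top x .
\]
For any $\epsilon\in(0,1/2)$, with probability at least $1-1/m$ we can find $x$ with $F(x)\le\min F+\epsilon$ in time $m\log^{C}(mU/\epsilon)$. The constant $C$ depends only on $a$ and $b$.
\end{theorem}

\begin{corollary}[Weighted $\ell_p$-Norm Flows]\label{cor:flow}
Fix $1<p<\infty$, let $w_e\in[1/U,U]$, and let $g,d$ be as above. With probability at least $1-1/m$, in time $m\log^{O_p(1)}(mU/\epsilon)$ we can find a flow with $\mathbf A^\top f=d$ that minimizes $\sum_ew_e|f_e|^p+g^\top f$ to within $\epsilon$.
\end{corollary}

We count exact arithmetic operations, and evaluations of $\psi_e$, $\psi_e'$ and fixed powers, at unit cost. The core of the algorithm is the following scheme.
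\begin{enumerate}[leftmargin=1.6cm,label=\bfseries Step \arabic*]
\item Choose about a $1/k$ fraction of the vertices, mostly by uniform sampling.
\item Solve the problem with these vertices grounded. This needs only local computation.
\item Recursively solve a small problem on the chosen vertices, and interpolate the answer.
\item Take a step in the better of the two directions found, and repeat.
\end{enumerate}

\subsection{Our Approach}

Near a current iterate, $|t|^p$ acts like a square for small steps and like a $p$-th power for large ones. The crossover differs from edge to edge. Which edges are strong therefore depends on the size of the step, and no single spanning tree or clustering suits every scale.

A recursive solver must also win a race. Shrinking the graph by a factor $k$ loses some approximation factor, and polynomially many recursive calls in that factor are needed to recover it. A nearly linear bound follows if the number of calls is smaller than $k$. We obtain a loss that does not grow with $k$ at all.

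\begin{theorem}[Vertex Sparsification via Uniform Sampling]\label{thm:sparsify}
Up to polylogarithmic factors independent of $k$, a regression problem on $m$ edges can be replaced by one with $m/k$ edges on a random set $R$ of vertices, in the following sense. Any fixed solution of the large problem probably restricts to an equally cheap solution of the small one. Every solution of the small problem extends from $R$ to an equally cheap solution of the large one.
\end{theorem}

The full statement is in Section \ref{sec:sparsify}. To prove it, we encode each loss by a few parallel edges that have both a capacity and a length. We then raise prices on edges until every ball, measured by length plus price, has fewer than $k$ vertices. Whenever a large ball forces a price increase, the same ball lets us connect the affected edges to a sampled vertex with little expected congestion. So a path either stays in a small ball, where brute force is affordable, or collects enough price to pay for a visit to the sample.

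This reweighting plays the role of the coherence reducing reweighting in \cite{CLMMPS}. Both are produced by repeatedly fixing one violated constraint, and both identify the part of the input on which a uniform sample can be trusted.

Moving between the large and small problems seems to cost a factor $\mathrm{poly}(k)$, which would lose the race. However, this cost arises only in problems where the values on $R$ are fixed. We solve those to constant accuracy without recursion, so it affects the work per call and not the number of calls.

\subsection{Road Map}
\begin{description}
\item[Section \ref{sec:background}] Earlier algorithms, and the ideas we take from them.
\item[Section \ref{sec:prelim}] Norms, networks and covers.
\item[Section \ref{sec:pins}] The reweighting that makes all balls small.
\item[Section \ref{sec:sparsify}] Vertex sparsification (Theorem \ref{thm:sparsify}).
\item[Section \ref{sec:local}] Solving problems in which the values on $R$ are fixed.
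\item[Section \ref{sec:algo}] The recursive algorithm (Theorem \ref{thm:main} and Corollary \ref{cor:flow}).
\end{description}

\section{Background}\label{sec:background}

\subsection{Sampling and $\ell_p$ Regression}
Row sampling extends from least squares to $\ell_p$ losses through Lewis weights \cite{CP}. Iterative refinement \cite{AKPS} reduces high accuracy $\ell_p$ regression to a sequence of crude approximations, and it combines well with sampling \cite{JLLS}. Sampling leaves a problem with at least as many rows as columns. On a sparse graph, that is the problem we started with.

\subsection{Regression on Graphs}
After Spielman and Teng \cite{ST}, Laplacian solvers were improved to $m(\log\log m)^{O(1)}\log(1/\epsilon)$ time \cite{JS}. Kyng, Peng, Sachdeva and Wang \cite{KPSW} adapted recursive preconditioning to unweighted $\ell_p$ flows, reaching almost linear time as $p$ grows. Adil, Bullins, Kyng and Sachdeva \cite{ABKS} treated weighted problems on slightly dense graphs. The bound $m^{1+o(1)}$ of \cite{CKLPPS} holds for general separable convex flow costs, including directed ones. Nearly linear bounds are known for $\ell_2$ flow diffusion \cite{CPW} and for low accuracy problems such as undirected maximum flow \cite{Peng}.

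\subsection{Related Techniques}
Making polylogarithmically many calls on graphs that are smaller by a polylogarithmic factor follows \cite{ST,Peng,CPW}. Requiring a preconditioner to be good only for a fixed vector follows \cite{CKPPR}. Our price updates are in the style of Garg and K\"onemann \cite{GK}, and their outcome resembles a local form of the linked hop-constrained expander decompositions of \cite{HRG}.

Lemma \ref{lem:small} is a flow sparsifier in the sense of \cite{LM} that also respects lengths. It combines R\"acke's averaging argument \cite{Racke} with the mixing of two metrics used in hop-constrained routing \cite{GHZ}. Expanders were used to sparsify $\ell_p$ objectives in \cite{KPSW,ABKS}. Boosting a crude oracle by descent is standard; see \cite{Sherman,Zuzic} for flows. Shifted losses come from \cite{DE}.

\section{Notation and Preliminaries}\label{sec:prelim}

Constants in $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$ depend only on $a$ and $b$. Let $m_0$ be the number of edges of the original input, and set $\Lambda=C_\Lambda\log^2(m_0U/\epsilon)$ for a large constant $C_\Lambda$. We write $X\lesssim Y$ for $X\le\Lambda^{O(1)}Y$. \textbf{This notation never hides a dependence on the parameter $k$.}

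\subsection{Admissible Losses}
An admissible loss is convex, and for $s,t>0$ it satisfies
\begin{equation}\label{eq:growth}
a\psi(t)\le t\psi'(t)\le b\psi(t),\qquad \min(s^a,s^b)\,\psi(t)\le\psi(st)\le\max(s^a,s^b)\,\psi(t).
\end{equation}
For $y\in\R$, the \emph{shifted loss} $\psi^{[y]}$ is the even function that vanishes at $0$ and has derivative $t\,\psi'(M)/M$ at $t>0$, where $M=\max(|y|,t)$. It is again admissible. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}[Second Order Error]\label{lem:bregman}
We have $\psi(y+t)-\psi(y)-\psi'(y)t=\Theta(\psi^{[y]}(t))$ and $\psi^{[y]}(t)=O(\psi(y)+\psi(t))$.
\end{lemma}

\subsection{Instances and Norms}
An \emph{instance} $G$ is a connected multigraph with a root and an admissible loss on each edge. It has $n$ vertices and $m$ edges. A \emph{potential} is a vector $x\in\R^V$ that vanishes at the root. Put $G(x)=\sum_e\psi_e(\nabla_ex)$, with gradient $G'(x)$, and define the norm
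\[
\norm{x}_G=\inf\{s>0:G(x/s)\le1\}.
\]
By \eqref{eq:growth}, $G(x)$ lies between $\norm x_G^a$ and $\norm x_G^b$. We evaluate norms by bisection and ignore the negligible error.

For a subspace $W$ of potentials, let $\norm r_W^*=\max\{r^\top x:x\in W,\ \norm x_G\le1\}$. We omit $W$ when it contains all potentials. An \emph{$\alpha$-oracle for $W$} takes $r$ and returns $x\in W$ with $\norm x_G\le1$ and $r^\top x\ge\norm r_W^*/\alpha$.

The \emph{unit length} of $e$ is the $t>0$ with $\psi_e(t)=1$. All our instances will have at most $m_0$ edges and unit lengths in $[2^{-\Lambda},2^\Lambda]$. This is checked in Section \ref{sec:algo}. It follows that
\begin{equation}\label{eq:range}
2^{-O(\Lambda)}\norm x_\infty\le\norm x_G\le2^{O(\Lambda)}\norm x_\infty .
\end{equation}
So if $W$ is spanned by a set of coordinates, the ellipsoid method \cite{GLS} gives a $2$-oracle in time polynomial in $\Lambda$ and the number of edges touching those coordinates.

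\subsection{Networks}
A \emph{network} $N$ is a multigraph whose edges have capacities $c_e>0$ and lengths $\ell_e>0$. Ours will have at most $m_0^{O(1)}$ edges, with capacities and lengths in $2^{\pm O(\Lambda)}$. Let $\omega$ be the admissible loss with $\omega'(t)=\min(t^{a-1},t^{b-1})$ for $t>0$. Then
\begin{equation}\label{eq:omega}
(|t|-1)_+\le\omega(t)\le\min(|t|^a,|t|^b)=O(\omega(t)).
\end{equation}
We give edge $e$ the loss $c_e\ell_e\,\omega(t/\ell_e)$ and write $N(x)$ for the total loss.

A \emph{path flow} is a collection of paths with nonnegative amounts. The \emph{load} of an edge is the total amount passing through it. The \emph{congestion} is the largest ratio of load to capacity, and the \emph{cost} is the sum of amount times length over all paths.

To \emph{embed} a network $H$ in $N$ is to assign to each edge of $H$ a walk in $N$ with the same endpoints and no greater length. The walk carries an amount equal to the capacity of that edge.

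\begin{lemma}[Embeddings Control Loss]\label{lem:embed}
If $H$ embeds in $N$ with loads $y_e$, then every $x$ satisfies $H(x)\le\sum_ey_e\ell_e\,\omega(\nabla_ex/\ell_e)$.
\end{lemma}
\begin{proof}
If $\sum_i\ell_i\le\ell$, convexity and $\omega(0)=0$ give $\ell\,\omega(\sum_it_i/\ell)\le\sum_i\ell_i\,\omega(t_i/\ell_i)$. Apply this to each walk.
\end{proof}

\subsection{Covers}
Set $D=10(\Lambda+1)$. We use the neighborhood covers of Awerbuch and Peleg \cite{AP}. A proof is in Appendix \ref{app}.

\begin{lemma}[Covers]\label{lem:cover}
Given a graph with edge lengths and $n\le2^\Lambda$ vertices, in polynomial time we can find vertex sets, called \emph{clusters}, with three properties. Every ball of radius $5$ lies in a cluster. Every cluster lies in a ball of radius $D$. Every vertex is in $O(\Lambda)$ clusters.

If all degrees are at most $k$ and all balls of radius $D$ have fewer than $k$ vertices, the time is $n(k\Lambda)^{O(1)}$.
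\end{lemma}

\section{Ball Shrinking Reweighting}\label{sec:pins}

Let $N$ be a network with $m_N$ edges, $n_N\le2m_N$ vertices and maximum degree at most $k$, where $k\ge2\Lambda$. Let $X$ contain each vertex independently with probability $2\Lambda/k$.

\begin{lemma}[Ball Shrinking Reweighting]\label{lem:pins}
For any $h>0$, in time $m_N(k\Lambda)^{O(1)}$ we can compute prices $\pi_e\in\{0\}\cup[1/n_N,2D]$, and a target $t(e)\in X$ for each edge of positive price, such that:
\begin{enumerate}
\item Under the edge lengths $\ell_e/h+\pi_e+1/n_N$, every ball of radius $D$ has fewer than $k$ vertices.
\item Join both endpoints of each priced edge $e$ to $t(e)$ by new edges of capacity $c_e\pi_e$ and length $2Dh$, called \emph{pins}. The pins embed in $N$ so that each edge $g$ has expected load $\lesssim c_g$.
\end{enumerate}
The procedure aborts with probability at most $2^{-\Lambda}$, in which case we count all loads as zero.
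\end{lemma}

\begin{proof}
Start with $z_e=1/(2n_N)$ and measure distances by $\ell_e/h+z_e$. For each vertex $v$ in turn, repeat the following step as long as the ball of radius $D$ around $v$ has at least $k$ vertices.

Take a shortest path tree from $v$ to a set $S$ of $k$ closest vertices. For a tree edge $e$, let $s_e$ be the fraction of $S$ below $e$. Put $\phi=\min_ec_e/s_e$, and update
\[
z_e\leftarrow z_e\,(1+\phi s_e/c_e)\qquad\text{for all tree edges }e .
\]
Choose a uniformly random vertex of $S\cap X$ as the target of this step, and abort if there is none.

Distances only increase, so all balls are small at the end. Only values $z_e\le D$ are updated, so $z_e\le2D$ throughout. Since $\log_2(1+u)\ge u$ on $[0,1]$, every edge $g$ satisfies
\begin{equation}\label{eq:load}
\sum_{\text{steps}}\phi s_g\le c_g\log_2(4Dn_N)\lesssim c_g .
\end{equation}
Each step doubles some $z_e$, so there are $O(m_N\Lambda)$ steps. Each takes $k^{O(1)}$ time by a truncated Dijkstra search. The sets $S$ do not depend on $X$, and each misses $X$ with probability at most $e^{-2\Lambda}$. This bounds the abort probability.

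Consider one step, with $z$ denoting the values before the update. It raises $c_ez_e$ by $\phi s_ez_e$. Send this amount from each endpoint of $e$ up the tree to $v$, and then down to the target. These walks have $\ell$-length at most $2Dh$. Every tree path from $v$ has total $z$ at most $D$, so
\[
\sum_{e\text{ equal to or below }g}\phi s_ez_e\le D\phi s_g,\qquad\qquad\sum_e\phi s_ez_e\le D\phi .
\]
By the first bound, the upward parts put load at most $2D\phi s_g$ on $g$. By symmetry, each vertex of $S$ is the target with probability at most $1/k$. Hence the downward parts, of total amount at most $2D\phi$, use $g$ with probability at most $s_g$. The expected load from this step is at most $4D\phi s_g$. By \eqref{eq:load}, the total over all steps is $\lesssim c_g$.

Finally, let $\pi_e=z_e$ if $z_e\ge1/n_N$, and $\pi_e=0$ otherwise. Then $z_e\le\pi_e+1/n_N$, which gives the first claim. For each priced edge, choose one step with probability proportional to its contribution to $c_ez_e$, and use that step's target and walks. The capacity $c_e\pi_e$ is at most twice the sum of these contributions, so expected loads at most double.
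\end{proof}

\section{Vertex Sparsification via Uniform Sampling}\label{sec:sparsify}

\begin{restated}
Let $G$ be an instance with $m>k^2$ edges, where $k\ge\Lambda^4$, and let $R_0$ be a vertex set containing the root. In time $m(k\Lambda)^{O(1)}$ we can either abort or compute a set $R\supseteq R_0$ and an instance $H$, on $R$ and some auxiliary vertices, such that:
\begin{enumerate}
\item $H$ has $\lesssim|R_0|+m/k$ edges. Its unit lengths lie within a factor $m^{O(1)}$ of the range of those of $G$.
\item Every $y$ with $\norm y_H\le1$ agrees on $R$ with some $x$ having $\norm x_G\lesssim1$.
\item For each fixed $x$ with $\norm x_G\le1$, with probability at least $3/4$ we do not abort and $x$ agrees on $R$ with some $y$ having $\norm y_H\lesssim1$.
\end{enumerate}
\end{restated}

We need four lemmas. The first turns losses into capacities and lengths. For each edge $e$ of $G$ and each $j=0,\dots,\lceil\log_22m\rceil$, find $\ell$ with $\psi_e(\ell)\in[2^{-j-1},2^{-j}]$. Create a copy of $e$ with length $\ell$ and capacity $\psi_e(\ell)/\ell$. Call the resulting network $N$, and let
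\[
\mathcal K=\Big\{f:\ |f_e|\le c_e\text{ for all edges $e$ of }N,\ \ \sum_e\ell_e|f_e|\le1\Big\}.
\]

\begin{lemma}[From Losses to Networks]\label{lem:convert}
Every potential $x$ satisfies $N(x)\lesssim G(x)$ and $\norm x_G\le8\max_{f\in\mathcal K}\sum_ef_e\nabla_ex$.
\end{lemma}
\begin{proof}
A copy of $e$ has loss $\psi_e(\ell)\,\omega(t/\ell)$, which is at most $\psi_e(t)$ by \eqref{eq:growth} and \eqref{eq:omega}. This proves the first claim.

For the second, scale $x$ so that $G(x)=1$. Edges with $\psi_e(\nabla_ex)\ge1/(2m)$ contribute at least $1/2$ to $G(x)$. For each of them, take the least $j\ge0$ with $2^{-j}\le\psi_e(\nabla_ex)$, and saturate copy $j$ in the direction of $\nabla_ex$. This costs $\psi_e(\ell)\le\psi_e(\nabla_ex)$, so the resulting flow is in $\mathcal K$. Since $|\nabla_ex|\ge\ell$, the copy contributes at least $\psi_e(\ell)\ge\psi_e(\nabla_ex)/4$ to the sum.
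\end{proof}

\subsection{Small Networks}
The next lemma removes all non-terminal vertices. It is too slow for the whole graph, so we will use it only on clusters.

\begin{lemma}[Sparsifying a Small Network]\label{lem:small}
Let $Q$ be a network with $q$ edges and a set of terminals. In time $(q\Lambda)^{O(1)}$ we can compute a network $H_Q$ on the terminals such that:
\begin{enumerate}
\item $H_Q$ embeds in $Q$ with congestion $\lesssim1$.
\item Any path flow between terminals in $Q$ can be rerouted in $H_Q$ between the same pairs. Its congestion grows by a factor of at most $3$, and its cost by a factor $\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given weights $w_e\in[1,8q]$, we first build a network $H(w)$ that has the second property and the first on average. Let $\lambda_e=w_e/c_e$ be the \emph{toll} of $e$. Let $h$ range over the powers of two from $\min\ell_e$ to $2\sum\ell_e$. Let $\rho$ range over the powers of two from $\min\lambda_e/(4D)$ to $2\sum\lambda_e$. There are $O(\Lambda)$ values of each.

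For each $(h,\rho)$, apply Lemma \ref{lem:cover} with lengths $\ell_e/h+\lambda_e/\rho$, and choose one terminal in every cluster that has any. Let $T_{h,\rho}(u)$ list the terminals chosen in the $O(\Lambda)$ clusters containing $u$. For each edge $e$, each endpoint $u$ of $e$, each $(h,\rho)$ with $2\rho$ also in range, and each pair of terminals in $T_{h,\rho}(u)\cup T_{h,2\rho}(u)$, join the pair by an edge with
\[
\text{capacity }c_e\min(1,\lambda_e/\rho)\quad\text{and length }4Dh .
\]
Embed this edge along a walk through $u$ of length at most $4Dh$ and toll at most $8D\rho$. Its capacity times the toll of its walk is at most $8Dc_e\lambda_e=8Dw_e$. So if $y_e$ is the load on $e$ divided by $c_e$, then
\begin{equation}\label{eq:average}
\sum_ew_ey_e\le\alpha\sum_ew_e\qquad\text{for some }\alpha\lesssim1\text{ independent of }w.
\end{equation}

Now let $P$ be a path between terminals $t$ and $t'$, and take $h\in[\ell(P),2\ell(P))$. Let $t_\rho$ be the terminal chosen in a cluster containing the ball of radius $5$ around $t$ at scale $(h,\rho)$. Define $t'_\rho$ in the same way. At the smallest $\rho$ all clusters are single vertices, so $t_\rho=t$ and $t'_\rho=t'$.

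Suppose $\rho<\lambda(P)$, and consider the shortest prefix of $P$ with toll above $\rho$. The first endpoint $u$ of each of its edges is within distance $2$ of $t$, at both scales $\rho$ and $2\rho$. So $t_\rho$ and $t_{2\rho}$ are in the lists of $u$. Also $\sum\min(1,\lambda_e/\rho)\ge1$ over this prefix. We can therefore send the flow of $P$ from $t_\rho$ to $t_{2\rho}$, using the edge generated by $e$ for at most a $\min(1,\lambda_e/\rho)$ fraction of it. The same holds from the other end of $P$.

For the largest $\rho<\lambda(P)$, every vertex of $P$ is within distance $2$ of both $t$ and $t'$ at scale $2\rho$. The same prefix thus carries the flow from $t_{2\rho}$ to $t'_{2\rho}$. In total we use $O(\Lambda)$ hops, each of length $4Dh\lesssim\ell(P)$. An edge generated by $e$ is used only when $e\in P$, and then for at most a $3\min(1,\lambda_e/\rho)$ fraction of the flow of $P$. This is the second property.

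It remains to average. Start with $w=\mathbf 1$. In round $i$, build $H(w)$, put $\sigma_i=1/\max(\alpha,\max_ey_e)$, and multiply each $w_e$ by $1+\sigma_iy_e$. Stop once $\sigma=\sum_i\sigma_i\ge1/\alpha$. Then $\sigma\le2/\alpha$, so \eqref{eq:average} keeps $\sum_ew_e\le q\exp(2)<8q$. Every round but the last doubles a weight, so there are $O(q\Lambda)$ rounds.

Let $H_Q$ be the union of these networks, with the capacities from round $i$ multiplied by $\sigma_i/\sigma$. Splitting flows in the same proportions preserves the second property. The congestion on $e$ is at most $\sigma^{-1}\log_2w_e\le\alpha\log_2 8q$.
\end{proof}

\subsection{Cutting Paths at Pins}
Declare every vertex of degree greater than $k$ in $N$ to be a terminal, and split it into leaves, one for each incident edge. We still call the network $N$, and we identify these leaves again at the end. Draw the sample $X$ of Section \ref{sec:pins}. The terminal set $R$ consists of $R_0$, the split vertices and $X$.

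Apply Lemma \ref{lem:pins} for each power of two $h$ from $\min\ell_e$ to $2n_N\max\ell_e$, obtaining prices $\pi^h$ and pins. For each $h$, apply Lemma \ref{lem:cover} with lengths $\ell_e/h+\pi^h_e+1/n_N$. For a cluster $C$, let $Q_C$ consist of the edges of $N$ inside $C$ and the pins, of all scales, that start in $C$. Its terminals are its vertices in $R$. Each $Q_C$ has $O(k^2\Lambda)$ edges, and each edge or pin is in $\lesssim1$ of these networks.

\begin{lemma}[Localizing Flows]\label{lem:cut}
A path flow between terminals in $N$ with congestion at most $1$ can be replaced by path flows between terminals in the networks $Q_C$, with the same total net flow at every terminal. Each of these has congestion at most $2$, and the total cost grows by a factor $\lesssim1$.
\end{lemma}

\begin{proof}
Take one path $P$, which we may assume is simple. For each scale $h<2\ell(P)$, divide its edges into \emph{windows}: an edge that starts at distance $s$ along $P$ belongs to window $\lfloor2s/h\rfloor$. There are at most $4\ell(P)/h$ windows.

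In every window of $\pi^h$-price at least $1$, take the shortest prefix of price at least $1$. \emph{Mark} one of its edges, chosen with probability proportional to price. Do the same for the shortest such suffix. An edge $e$ is marked at scale $h$ with probability at most $2\pi^h_e$.

Delete each marked edge from $P$. Join its endpoints to its target by its two pins, at one scale where it was marked. This turns $P$ into a chain of walks between terminals. Each walk is a maximal unmarked subpath $P'$, together with a pin at each end that is not an end of $P$. The pins of scale $h$ add length at most $(8\ell(P)/h)\cdot4Dh$, so the total length is $\lesssim\ell(P)$.

We claim that each $P'$ lies in a cluster. This is clear if it is a single vertex. Otherwise take $h\in[\ell(P'),2\ell(P'))$. The edges of $P'$ fall into at most three windows of scale $h$. Since $\ell(P')>h/2$, no window contains both an edge before $P'$ and an edge after it. So $P'$ meets each window in a prefix or a suffix. Each such part has price less than $1$, as otherwise it would contain a mark. Hence
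\[
\sum_{e\in P'}\big(\ell_e/h+\pi^h_e+1/n_N\big)\le1+3+1=5 ,
\]
and $P'$ lies in a cluster $C$ of scale $h$. Route its walk in $Q_C$, shortcutting any cycles.

Finally, average over the marks. Edges of $N$ receive no more load than before. A pin of $e$ at scale $h$ receives load at most $2\pi_e^hc_e$, which is twice its capacity.
\end{proof}

\subsection{Completing the Construction}
The networks $H_{Q_C}$ have few vertices between them, but many edges. Expander decomposition removes the excess. The proof is in Appendix \ref{app}.

\begin{lemma}[Edge Sparsification]\label{lem:edges}
Let $H_0$ be a network on $R$ with $m'\le m^{O(1)}$ edges. In time $\lesssim m'$ we can either abort or build a network $H$, on $R$ and auxiliary vertices, with $\lesssim|R|+m/k$ edges and $H_0(y)=O(H(y))$ for all $y$. With probability at least $0.99$ we do not abort and every $x\in\R^R$ extends to some $y$ with $H(y)\lesssim H_0(x)$.
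\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:sparsify}]
Let $H_0$ be the union of the networks $H_{Q_C}$ from Lemma \ref{lem:small}, and obtain $H$ from Lemma \ref{lem:edges}. Abort if a subroutine does, or if $|X|>100\,\E|X|$. The total time is $m(k\Lambda)^{O(1)}$. There are $\lesssim m/k$ split and sampled vertices, which gives the edge count.

\emph{Range.} In $N$, all lengths and inverse capacities are within a factor $m^{O(1)}$ of the range of unit lengths of $G$. Every later step preserves this, with a larger absolute exponent. For Lemma \ref{lem:small}, note that $c_e\min(1,\lambda_e/\rho)\ge\min(c_e,1/\rho)$, and that $\sigma_i/\sigma=\Omega(1/q)$ by \eqref{eq:average}. By \eqref{eq:omega}, the unit length of a network edge is $\Theta(\ell^{1-1/\theta}c^{-1/\theta})$ with $\theta\in\{a,b\}$. Up to a constant, this is a weighted geometric mean of $\ell$ and $1/c$.

\emph{Extension.} Let $\norm y_H\le1$, so that $H_0(y)=O(1)$. By Lemma \ref{lem:convert} and the minimax theorem,
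\[
\min_{x:\ x=y\text{ on }R}\norm x_G\le8\max_f\sum_ef_e\nabla_ex ,
\]
where $f$ ranges over the flows in $\mathcal K$ that are conserved outside $R$. For such $f$ the sum depends only on $y$ and the net flows at the terminals.

Decompose $f$ into paths between terminals with no terminal in their interiors, discarding cycles. These are also paths of the split network. Lemmas \ref{lem:cut} and \ref{lem:small} reroute them as a flow $f'$ in $H_0$ with the same net flows, congestion at most $6$ and cost $\lesssim1$. By \eqref{eq:omega},
\[
\sum_ef'_e\nabla_ey\le\sum_e|f'_e|\ell_e+6\sum_ec_e(|\nabla_ey|-\ell_e)_+\le\sum_e|f'_e|\ell_e+6H_0(y)\lesssim1 .
\]
This proves the second claim. Applying it to multiples of a $y$ with $H(y)=0$ shows that $H$ is connected.

\emph{Restriction.} Fix $x$ with $G(x)\le1$. By Lemmas \ref{lem:embed} and \ref{lem:small} and the bounded overlap of the $Q_C$, we have $H_0(x)\lesssim N(x)+\Pi(x)$, where $\Pi$ is the network of all pins. By Lemmas \ref{lem:embed} and \ref{lem:pins}, $\E\,\Pi(x)\lesssim N(x)$. By Lemma \ref{lem:convert}, $N(x)\lesssim1$. Markov's inequality now gives $H_0(x)\lesssim1$ except with probability $0.1$. All other failures together have probability at most $0.03$, and Lemma \ref{lem:edges} supplies $y$.
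\end{proof}

\section{Solving Between the Sampled Vertices}\label{sec:local}

For a vertex set $R$ containing the root, let $W_R$ be the space of potentials that vanish on $R$. We first give a crude oracle for $W_R$. We then show how any crude oracle can be improved.

\begin{lemma}[Local Oracle]\label{lem:local}
In time $m(k\Lambda)^{O(1)}$ we can find a set $R_0$ of $\lesssim 1+m/k$ vertices with the following property. For every $R\supseteq R_0$, there is a $(k\Lambda)^{O(1)}$-oracle for $W_R$ that runs in time $m(k\Lambda)^{O(1)}$.
\end{lemma}

\begin{proof}
Let $s_0=2^{-\Lambda}/m$, and let $s$ range over the $O(\Lambda)$ values $s_0,2s_0,4s_0,\dots$ up to $n2^\Lambda$. For each $s$, compute a maximum spanning tree $T_s$ under the weights $\psi_e(s)$. Find at most $n/k$ vertices whose removal leaves components of fewer than $k$ vertices, by repeatedly removing a deepest vertex whose subtree has size at least $k$. Let $R_0$ contain all these vertices, the root, and every vertex of degree greater than $k$.

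Call the components of $T_s-R$ the \emph{blocks} of scale $s$. Each block touches at most $k^2$ edges. Let $x\in W_R$ attain $\norm r^*_{W_R}$. Split $x$ into bands:
\[
x^{(0)}_u=\sgn(x_u)\min(s_0,|x_u|),\qquad x^{(s)}_u=\sgn(x_u)\min\big(s,(|x_u|-s)_+\big).
\]
The bands sum to $x$. Each is a $1$-Lipschitz function of $x$, so it has loss at most $1$. Write $x^{(s)}_B$ for the restriction of $x^{(s)}$ to a block $B$ of scale $s$. We claim that
\begin{equation}\label{eq:blocks}
\sum_BG(x^{(s)}_B)\le1+2k^{b+2}.
\end{equation}

Edges inside blocks contribute at most $1$. Consider an edge $e=(u,v)$ with $u\in B$, $v\notin B$ and $x^{(s)}_u\neq0$. It contributes at most $\psi_e(s)$ to $G(x_B^{(s)})$. The path in $T_s$ from $u$ to $v$ reaches $R$ within $k$ steps, and each of its edges $g$ has $\psi_g(s)\ge\psi_e(s)$. Since $|x_u|\ge s$ and $x$ vanishes on $R$, one of these first edges has $|\nabla_gx|\ge s/k$. So $\psi_e(s)\le k^b\psi_g(\nabla_gx)$ for an edge $g$ touching $B$. Each $g$ is charged at most $2k^2$ times, which proves \eqref{eq:blocks}. The same bound holds for $x^{(0)}$ with the blocks of scale $s_0$, because $\psi_e(s_0)\le1/m$.

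Choose the best band and scale it down. We obtain, at one scale, vectors $z_B$ supported on blocks with
\[
\sum_BG(z_B)\le1\qquad\text{and}\qquad\sum_Br^\top z_B\ge\norm r^*_{W_R}/(k\Lambda)^{O(1)}.
\]
Group the blocks by rounding $G(z_B)$ up to a value $2^{-j}$ with $0\le j\le\lceil\log_2n\rceil$. Group $j$ has at most $2^{j+1}$ blocks, and some group holds an $\Omega(1/\Lambda)$ fraction of the gain.

The oracle tries every scale and every $j$. On each block it maximizes $r^\top z$ subject to $G(z)\le2^{-j}$, to within a factor $2$, by the ellipsoid method. It then adds the $2^j$ best solutions. An edge touches at most two blocks, so the sum has norm at most $2$ by convexity. It returns half of the best sum.
\end{proof}

\begin{lemma}[Boosting]\label{lem:boost}
There is a constant $C_0\ge2$, depending only on $a$ and $b$, such that the following holds. Given an $\alpha$-oracle for $W=W_R$, each task below takes $(\alpha\Lambda)^{O(1)}$ oracle calls and $m(\alpha\Lambda)^{O(1)}$ further time.
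\begin{enumerate}[label=(\alph*)]
\item Implement a $C_0$-oracle for $W$.
\item Given $r$, find $r_R$ supported on $R$ with $\norm{r-r_R}^*\le C_0\norm r_W^*$.
\item Given values on $R$, extend them to a potential whose norm is at most $C_0$ times the least possible.
\end{enumerate}
\end{lemma}

\begin{proof}
All three use one descent procedure. Suppose $\norm{x_0}_G\le1$, $\norm r_W^*\le1$ and $0<\delta<1$. On $x_0+W$ define
\[
\Phi(x)=G(x)-r^\top(x-x_0).
\]
Then $\Phi(x_0)\le1$, and $\Phi(x)\ge\norm x_G^a-\norm x_G-1$ when $\norm x_G\ge1$. So wherever $\Phi\le1$ we have $\norm x_G=O(1)$ and $\Phi\ge-O(1)$. At such a point, Lemma \ref{lem:bregman} and \eqref{eq:growth} give
\[
\Phi(x+\eta z)\le\Phi(x)-\eta\,(r-G'(x))^\top z+O(\eta^a)
\]
for $z\in W$, $\norm z_G\le1$ and $0\le\eta\le1$.

Call the oracle on $r-G'(x)$. If its gain exceeds $\delta/\alpha$, take a step with $\eta$ a small constant times $(\delta/\alpha)^{1/(a-1)}$. This lowers $\Phi$ by at least $\eta\delta/(2\alpha)$. After $(\alpha/\delta)^{O(1)}$ calls we therefore reach a point $x$ with
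\begin{equation}\label{eq:descent}
\norm x_G=O(1),\qquad\norm{r-G'(x)}_W^*\le\delta,\qquad\Phi(x)\le\Phi(x')+\delta\norm{x-x'}_G
\end{equation}
for all $x'\in x_0+W$. The last inequality is convexity.

(a) One oracle call estimates $\norm r_W^*$ to within $\alpha$. Try $O(\log 2\alpha)$ scalings of $r$ by powers of two, capping the number of steps in each. For one of them $\norm r_W^*\in[1/2,1]$. Run the descent from $x_0=0$. If $z$ attains $\norm r^*_W$, then $\Phi(\eta z)\le\eta^a-\eta/2\le-\Omega(1)$ for a suitable constant $\eta$. For a small constant $\delta$, \eqref{eq:descent} then gives $r^\top x\ge-\Phi(x)=\Omega(1)$. Normalize all outputs and return the best.

(b) Use (a) to scale $r$ so that $\Omega(1)\le\norm r_W^*\le1$. Run the descent from $0$ with a small constant $\delta$, and replace $r$ by $r-G'(x)$. This at least halves $\norm r_W^*$. The change is small in the \emph{full} dual norm, since $G'(x)^\top z\le G(x+z)=O(1)$ for every potential $z$ with $\norm z_G\le1$. Undo the scaling and repeat $O(\Lambda)$ times. The changes form a geometric series, of total norm $O(\norm r^*_W)$ for the original $r$. By \eqref{eq:range}, the entries that remain outside $R$ are now small enough to be set to zero within the same bound.

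(c) Start from the extension by zero. Scale the current extension $x_0$ to have norm $1$, and run the descent with $r=0$. If some extension $x'$ has norm at most $2^{-b-1}$, then \eqref{eq:descent} gives $G(x)\le2^{-b-1}+O(\delta)\le2^{-b}$, so $\norm x_G\le1/2$. Repeat as long as the norm halves. By \eqref{eq:range} this happens $O(\Lambda)$ times.
\end{proof}

\section{Applications to Regression Algorithms}\label{sec:algo}

\subsection{Algorithm Descriptions}
Two routines call each other. \textsc{Crude} carries out Steps 1 to 3 from the introduction, and \textsc{Maximize} boosts its output. The parameter $k$ is a fixed power of $\Lambda$, chosen below.

\begin{algorithm}[H]
\caption{\textsc{Crude}$(G,r)$}
\begin{algorithmic}[1]
\STATE Compute $R_0$ by Lemma \ref{lem:local} and $(R,H)$ by Theorem \ref{thm:sparsify}. Return $0$ on an abort.
\STATE Using the local oracle for $W_R$, compute $x_1$ by Lemma \ref{lem:boost}(a) and $r_R$ by Lemma \ref{lem:boost}(b).
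\STATE \textbf{Recursively} compute $y=\textsc{Maximize}(H,r_R)$, taking $r_R=0$ on auxiliary vertices.
\STATE Extend the values of $y$ on $R$ to a potential $x_2$ by Lemma \ref{lem:boost}(c).
\RETURN whichever of $x_1,x_2$, scaled to unit norm if nonzero, has the larger inner product with $r$.
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[H]
\caption{\textsc{Maximize}$(G,r)$}
\begin{algorithmic}[1]
\STATE If $m\le k^2$, return the answer of the ellipsoid method.
\STATE Form an oracle that runs \textsc{Crude} independently $\lceil\Lambda\rceil$ times and keeps the best answer.
\RETURN the result of Lemma \ref{lem:boost}(a) for this oracle, on the space of all potentials.
\end{algorithmic}
\end{algorithm}

\subsection{Runtime Analysis}

\begin{lemma}\label{lem:maximize}
For a suitable $k=\Lambda^{O(1)}$, \textsc{Maximize} runs in time $m\Lambda^{O(1)}$. On each input it meets the guarantee of a $C_0$-oracle with probability at least $0.9$.
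\end{lemma}

\begin{proof}
We use induction on $m$, and first analyze \textsc{Crude}. Scale so that $\norm r^*=1$, and fix $x^*$ with $\norm{x^*}_G\le1$ and $r^\top x^*=1$. Let $\beta\ge1$, with $\beta\lesssim1$, bound the losses in parts 2 and 3 of Theorem \ref{thm:sparsify}. With probability at least $1/2$, part 3 holds for $x^*$ and the recursive call succeeds. Assume both, and put $\theta=1/(4C_0^3\beta^2)$.

If $\norm r^*_{W_R}\ge\theta$, then $r^\top x_1\ge\theta/C_0$. Otherwise $\norm{r-r_R}^*\le C_0\theta\le1/2$, so $r_R^\top x^*\ge1/2$. By part 3 and the guarantee of the recursive call, $r_R^\top y\ge1/(2C_0\beta)$. By part 2, $\norm{x_2}_G\le C_0\beta$. Therefore
\[
r^\top x_2\ge r_R^\top y-\norm{r-r_R}^*\norm{x_2}_G\ge\frac1{2C_0\beta}-C_0^2\beta\theta=\frac1{4C_0\beta}.
\]
In both cases the normalized gain is at least $\theta/C_0$.

So \textsc{Maximize} has an $\alpha$-oracle with $\alpha\lesssim1$, which fails with probability at most $2^{-\Lambda}$ per call. By Lemma \ref{lem:boost} it runs \textsc{Crude} at most $\Lambda^{c_1}$ times, and a union bound proves correctness. Each $H$ has at most $m\Lambda^{c_2}/k$ edges. The constants $c_1$ and $c_2$ \emph{do not depend on $k$}. The running time therefore satisfies
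\[
T(m)\le m(k\Lambda)^{O(1)}+\Lambda^{c_1}\,T(m\Lambda^{c_2}/k).
\]
With $k=\lceil2\Lambda^{c_1+c_2+4}\rceil$, the recursive calls have total size at most $m/2$. Hence $T(m)\le m\Lambda^{O(1)}$.
\end{proof}

The recursion has depth at most $\log_2m_0$, and each level widens the range of unit lengths by $m_0^{O(1)}$. If the initial unit lengths are in $(m_0U/\epsilon)^{\pm O(1)}$, all later ones are thus in $[2^{-\Lambda},2^\Lambda]$ for large enough $C_\Lambda$, as assumed in Section \ref{sec:prelim}.

\subsection{Achieving High Accuracy}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a root, start from $x=0$, and accept only steps that lower $F$. Since the losses grow at least like $|t|^a/U$ for $|t|\ge1$, every potential with $F(x)\le F(0)$ has entries bounded by $(mU)^{O(1)}$. The same bound holds for $F(0)-\min F$.

At the current point put $y_e=\nabla_ex-g_e$, $r=-F'(x)$ and $S(z)=\sum_e\psi_e^{[y_e]}(\nabla_ez)$. By Lemma \ref{lem:bregman},
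\begin{equation}\label{eq:refine}
F(x+z)=F(x)-r^\top z+\Theta(S(z)).
\end{equation}
Suppose the gap $\gamma=F(x)-\min F$ exceeds $\epsilon$, and let $z^*$ be the step to the minimizer. Let $\nu$ be the least power of two that is at least $\max(\gamma,S(z^*))$. Then $\epsilon\le\nu\le(mU)^{O(1)}$, and \eqref{eq:refine} gives $r^\top z^*=\gamma+\Theta(S(z^*))=\Omega(\nu)$.

The losses of $S/\nu$ are admissible and have unit lengths in $(mU/\epsilon)^{\pm O(1)}$. By Lemma \ref{lem:maximize}, \textsc{Maximize}$(S/\nu,r)$ returns $z$ with $S(z)\le\nu$ and $r^\top z=\Omega(\nu)$, with probability at least $0.9$. For a small constant $\eta$, \eqref{eq:refine} and \eqref{eq:growth} give
\[
F(x+\eta z)\le F(x)-\Omega(\eta\nu)+O(\eta^a\nu)\le F(x)-\Omega(\gamma).
\]
We try all $O(\Lambda)$ values of $\nu$, each $\lceil\Lambda\rceil$ times, and keep the best step. After $O(\Lambda)$ rounds the gap is at most $\epsilon$, except with probability $O(\Lambda)2^{-\Lambda}\le1/m$.
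\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flow}]
Let $\psi_e$ be the convex conjugate of $w_e|f|^p$. It is a multiple of $|t|^{p/(p-1)}$, with coefficient in $(2U)^{\pm O(1)}$. Let $x^*$ minimize $F$, and put $y^*_e=\nabla_ex^*-g_e$. The flow $f^*_e=\psi_e'(y_e^*)$ satisfies $\mathbf A^\top f^*=d$ and the optimality conditions of the flow problem.

Apply Theorem \ref{thm:main} with error $(\epsilon/mU)^c$, and put $y_e=\nabla_ex-g_e$. By Lemma \ref{lem:bregman}, for every edge,
\[
F(x)-F(x^*)=\Omega\big(\psi_e^{[y^*_e]}(y_e-y_e^*)\big)\ge(mU)^{-O(1)}\min(1,|y_e-y^*_e|)^b .
\]
The function $\psi'_e$ is H\"older continuous on the relevant range, with constant $(mU)^{O(1)}$. So for a large constant $c$, the flow $f_e=\psi_e'(y_e)$ is entrywise within any desired fixed power of $\epsilon/mU$ of $f^*$. Route the remaining demand $d-\mathbf A^\top f$ along a spanning tree, which increases this distance by a factor $O(m)$. The objective is $(mU)^{O(1)}$-Lipschitz on this range, so the result is within $\epsilon$ of optimal.
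\end{proof}

\subsection{Scope of the Method}
The exponent $C$ is large, and we have not optimized it. It grows without bound as $a\to1$ or $b\to\infty$, so we do not obtain nearly linear time for exact maximum flow or minimum cost flow. The algorithm uses the graph structure of $\mathbf A$ throughout and gives no new bound for general matrices. We have not analyzed its bit complexity.

\appendix
\section{Deferred Proofs}\label{app}

\subsection{Second Order Error}
\begin{proof}[Proof of Lemma \ref{lem:bregman}]
By symmetry assume $t>0$, and put $M=\max(|y|,t)$. By \eqref{eq:growth}, $\psi^{[y]}(t)=\Theta(t^2\psi'(M)/M)$. This is $O(M\psi'(M))=O(\psi(y)+\psi(t))$.

Admissibility makes $\psi'$ absolutely continuous, with $\psi''(s)=\Theta(\psi'(|s|)/|s|)$ almost everywhere. The error we must estimate is $\int_0^t(t-u)\psi''(y+u)\,du$.

For the lower bound, the points $u\in[0,t/2]$ with $M/8\le|y+u|\le2M$ have measure at least $t/4$. At these points $\psi''(y+u)=\Theta(\psi'(M)/M)$. For the upper bound, if $t\le|y|/2$ then the same estimate holds on all of $[0,t]$. Otherwise $t\ge M/2$, and the error is at most $t\,|\psi'(y+t)-\psi'(y)|=O(t\psi'(M))$.
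\end{proof}

\subsection{Covers}
\begin{proof}[Proof of Lemma \ref{lem:cover}]
Write $B(v,s)$ for the ball of radius $s$ around $v$. We work in phases. A phase starts with the set $Y$ of vertices $v$ for which $B(v,5)$ has not yet been covered. While $Y$ is nonempty, pick $v\in Y$ and take the least $i\ge0$ with
\[
|Y\cap B(v,10i+10)|\le2\,|Y\cap B(v,10i)| .
\]
Then $i\le\log_2n\le\Lambda$. Output the union of the balls $B(u,5)$ over $u\in Y\cap B(v,10i)$, and delete $B(v,10i+10)$ from $Y$.

The clusters of one phase are disjoint, and they serve at least half of the initial $Y$. So there are $O(\Lambda)$ phases. Each step explores only $B(v,D)$, which gives the time bound.
\end{proof}

\subsection{Edge Sparsification}
We use the following theorem of Saranurak and Wang \cite{SW}. Given an unweighted graph with $q$ edges and $\phi\in(0,1)$, a randomized algorithm runs in time $O(q\log^4q/\phi)$ and partitions the vertices. With high probability in $q$, each part induces a subgraph of conductance at least $\phi$, and $O(\phi q\log^3q)$ edges join different parts.

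\begin{proof}[Proof of Lemma \ref{lem:edges}]
Round lengths to powers of two, merge parallel edges of equal length by adding capacities, and round capacities to powers of two. This changes $H_0(y)$ by a constant factor. The edges now form $O(\Lambda^2)$ simple graphs, each with a single loss $\psi$.

While one of these graphs has more than $m/k$ edges, decompose it with $\phi=\Theta(\Lambda^{-3})$. Abort unless at most half of its edges join different parts. Replace the edges inside each nontrivial part by a star on a new center, and continue with the remaining edges. In the star, a vertex $u$ of degree $\deg(u)$ within its part gets the loss $\deg(u)\psi$; that is, its capacity is multiplied by $\deg(u)$. Keep the edges left at the end.

The result has $\lesssim|R|+m/k$ edges. There are $O(\Lambda^3)$ decompositions, each on more than $k\ge\Lambda^4$ edges, so all succeed with probability at least $0.99$. For any center value $\mu$ we have $\psi(y_u-y_v)=O(\psi(y_u-\mu)+\psi(y_v-\mu))$. Hence $H_0(y)=O(H(y))$.

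Conversely, given $x$, let the center value $\mu$ of a part be a degree-weighted median of $x$ on that part. Put $\gamma_u=\psi((x_u-\mu)_+)$, which vanishes on at least half of the volume. Integrating the conductance inequality over the level sets of $\gamma$ gives
\[
\phi\sum_u\deg(u)\gamma_u\le\sum_{e=(u,v)}|\gamma_u-\gamma_v|\le\sum_e|\nabla_ex|\,\psi'(s_e),
\]
where $s_e$ is the larger value of $(x-\mu)_+$ at the ends of $e$.

If $|\nabla_ex|\le\phi s_e/(2b)$, then by \eqref{eq:growth} the term of $e$ is at most $\frac\phi2\psi(s_e)$. These terms sum to at most half of the left side. Otherwise $s_e\le s:=2b|\nabla_ex|/\phi$, and the term is at most $s\psi'(s)\le b\psi(s)\lesssim\psi(\nabla_ex)$. So $\sum_u\deg(u)\gamma_u\lesssim\sum_e\psi(\nabla_ex)$. The same argument applies to $(\mu-x)_+$. Summing over all parts gives $H(y)\lesssim H_0(x)$.
\end{proof}

\end{document}
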